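\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spec}{spec}
\newcommand\R{\mathbb R}
\newcommand\N{\mathbb N}
\newcommand\Z{\mathbb Z}
\newcommand\G{\mathbb G}
\renewcommand\P{\mathbb P}
\newcommand\E{\mathbb E}
\newcommand\e{\mathrm{e}}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cJ{\mathcal J}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\cN{\mathcal N}
\newcommand\cX{\mathcal X}
\newcommand\eps{\varepsilon}
\newcommand\vphi{\varphi}
\newcommand\La{\Lambda}
\newcommand\Th{\Theta}
\newcommand{\abs}[1]{\left\lvert #1 \right\rvert}
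\newcommand{\norm}[1]{\left\lVert #1 \right\rVert}
\newcommand{\scal}[1]{\left\langle #1 \right\rangle}
\newcommand{\set}[1]{\left\{ #1 \right\}}
\newcommand{\pa}[1]{\left( #1 \right)}
\newcommand{\fl}[1]{\left\lfloor #1 \right\rfloor}
\newcommand{\qtx}[1]{\quad\text{#1}\quad}

\begin{document}

\title[Variable range hopping in the Anderson model]{Mott's law of variable range hopping for the Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Mott's law of variable range hopping for the Anderson model on $\Z^d$, $d\ge2$. Electrons hop between the exact eigenstates of the random Schr\"odinger operator, at the rates given by the golden rule. If the Fermi energy lies in the region of localization and the density of states there is positive, the resulting Miller--Abrahams network has conductivity $\exp\{-(1+o(1))(T_0/T)^{1/(d+1)}\}$ as the temperature $T$ goes to zero. We express $T_0$ through the density of states, the decay rate of the Green's function, and a percolation threshold. The exponent $1/(d+1)$ persists for the many-electron dynamics with Pauli exclusion. Previous proofs of Mott's law concerned effective models, in which the independence of the energies and the exponential form of the overlaps are postulated.
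\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

An Anderson insulator conducts at positive temperature because phonons induce transitions between its localized eigenstates. Mott \cite{Mo} predicted that in dimension $d\ge 2$ the dc conductivity behaves at low temperature as
\[
\sigma\approx \exp\set{-(T_0/T)^{1/(d+1)}}.
\]
The standard explanation has two parts. Miller and Abrahams \cite{MA} reduced the rate equations to a resistor network whose nodes are the eigenstates. Ambegaokar, Halperin and Langer \cite{AHL}, and also Shklovskii and Efros and Pollak (see \cite{SE}), argued that the conductivity of this network is governed by a percolation threshold.

The mathematical work on this law starts from an effective model. The eigenstates are replaced by the points of a stationary point process, their energies by independent marks, and their overlaps by $\e^{-c\abs{x-y}}$. For such models, a lower bound with Mott's exponent was proven by Faggionato, Schulz-Baldes and Spehner \cite{FSS}, and an upper bound by Faggionato and Mathieu \cite{FMa}. Faggionato \cite{F2} then determined the constant in terms of a Poisson percolation problem. No Schr\"odinger operator appears in these results. For the Anderson model itself, eigenvalues and localization centers are known to be locally Poisson \cite{Mi,KN,GK}, and there is a bound on the ac conductivity at zero temperature \cite{KLM}, which concerns a different formula of Mott. To our knowledge, neither bound in the hopping law has been proven for a network built from the eigenstates of a random Schr\"odinger operator.

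There are three obstacles. Localization bounds the overlaps only from above, and eigenfunctions on the lattice obey no deterministic lower bound. The constant $T_0$ depends on the exact rate of decay, which is needed for all eigenfunctions near the Fermi energy at once. Finally, eigenstates are not local functions of the potential, since an arbitrarily distant resonance can split a state in two. Thus local Poisson convergence does not by itself say anything about percolation.

In this article we overcome these obstacles and prove Mott's law, with its constant, for the Anderson model. The main tool is the idea behind the eigensystem multiscale analysis of Elgart and Klein \cite{EK}. An eigenfunction is expanded in the eigensystem of a small box, and Wegner estimates between boxes show that the boxes resonant with its eigenvalue all lie in one place. Away from that place the eigenfunction must decay. This holds for all eigenvalues simultaneously, on an event determined by the potential in a finite region. We run one step of this argument with boxes whose side is logarithmic in the hopping length, and obtain the exact rate of decay. The same expansion lets us certify conducting links between infinite volume eigenstates by finite volume events.

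The other ingredients have the following origins. The rate of decay is a norm obtained by subadditivity, as in Zerner's work \cite{Z} on energies below the spectrum. There the Green's function is positive; here cancellations are controlled by averaging over one site, in the manner of the fractional moment method \cite{AM,AW}. The percolation threshold enters as in \cite{AHL,F2}, the test function for the upper bound is modeled on \cite{FMa}, and the supercritical estimate adapts the method of Grimmett and Marstrand \cite{GM}. Unlike \cite{EK}, we also use Minami's estimate. As in the works on hopping cited above, the golden rule rates are the starting point; we do not derive them from an electron--phonon Hamiltonian.

\section{Definitions and results}\label{secdef}

Throughout the paper $d\ge2$.

\begin{definition}
The Anderson model is the operator $H=H_\omega=-\Delta+V_\omega$ on $\ell^2(\Z^d)$. Here $(\Delta\vphi)(x)=\sum_{\abs{y-x}=1}\vphi(y)$, $V_\omega(x)=\omega_x$, and the $\omega_x$ are independent with a common bounded density $\rho$ of compact support.
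\end{definition}

A box is a product of $d$ integer intervals of equal length. We write $\norm{x}=\max_j\abs{x_j}$, $\La_L(x)=\set{y\in\Z^d;\ \norm{y-x}\le L}$, and $\La_L=\La_L(0)$. The restriction of $H$ to $\ell^2(\Th)$ is denoted by $H_\Th$, and $G_\Th(x,y;z)=\scal{\delta_x,(H_\Th-z)^{-1}\delta_y}$.

\begin{definition}\label{defadm}
Let $I$ be a compact interval and $\mu$ an interior point of $I$. The pair $(I,\mu)$ is admissible if the following holds:
\begin{enumerate}[(i)]
\item There are $s\in(0,1)$ and $C,m>0$ such that
\begin{equation}\label{FM}
\E\abs{G_\La(x,y;z)}^s\le C\e^{-m\norm{x-y}}
\end{equation}
for all boxes $\La$, all $x,y\in\La$, and all $z$ with real part in a neighborhood of $I$.
\item The integrated density of states has a derivative $n(\mu)>0$ at $\mu$.
\end{enumerate}
\end{definition}

Condition (i) is the usual fractional moment condition for localization. At large disorder it holds with $I$ containing the whole spectrum \cite{AM}; see \cite{AW} for other regimes. Condition (ii) holds for almost every $\mu$ with respect to the density of states measure. We fix an admissible pair and call $\mu$ the Fermi energy.

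With probability one, the spectrum of $H$ in $I$ is pure point \cite{AM} and simple \cite{Si}. We let $\Sigma$ be the set of eigenvalues in $I$, and $\psi_\lambda$, $\lambda\in\Sigma$, the real normalized eigenfunctions. The center $x_\lambda$ is the lexicographically first point where $\abs{\psi_\lambda}$ is maximal. The translated potential $\omega^y=(\omega_{x+y})_{x\in\Z^d}$ has the same set $\Sigma$, with centers $x_\lambda-y$.

At inverse temperature $\beta\ge1$, the Miller--Abrahams network joins distinct $\lambda,\lambda'\in\Sigma$ by the conductance
\begin{equation}\label{cond}
F_\beta(\lambda-\mu,\lambda'-\mu)\sum_{x\in\Z^d}\psi_\lambda(x)^2\psi_{\lambda'}(x)^2 .
\end{equation}
If the electron density at each site is coupled to a phonon bath with spectral density $\mathsf J$, the golden rule gives
\begin{equation}\label{golden}
F_\beta(t,t')=\frac{\beta\,\mathsf J(\abs{t-t'})}{8\cosh\frac{\beta t}2\,\cosh\frac{\beta t'}2\,\sinh\frac{\beta\abs{t-t'}}2}.
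\end{equation}
We only assume that $F_\beta$ is symmetric and measurable and that, for some $C,\kappa>0$ and all distinct $t,t'\in I-\mu$,
\begin{gather}\label{Fbound}
C^{-1}\beta^{-\kappa}\abs{t-t'}^\kappa\e^{-\beta h(t,t')}\le F_\beta(t,t')\le C\beta^\kappa\e^{-\beta h(t,t')},\\
\text{where}\quad h(t,t')=\tfrac12\pa{\abs t+\abs{t'}+\abs{t-t'}}\ge\max\set{\abs t,\abs{t'}}.\notag
\end{gather}
This covers \eqref{golden} whenever $c\,t^\kappa\le\mathsf J(t)\le Ct$ for $0\le t\le\abs I$, as well as the choice $F_\beta=\e^{-\beta h}$ of \cite{AHL}.

\begin{definition}\label{defsigma}
A voltage is a function $v(\lambda)=x_\lambda\cdot e_1+g_\omega(\lambda)$ on $\Sigma$, where $g$ is bounded, jointly measurable, and $g_{\omega^y}=g_\omega$ for all $y\in\Z^d$. The power it dissipates at the site $x$ is
\begin{equation}\label{Dv}
D_v(x)=\tfrac12\sum_{\lambda\ne\lambda'}\psi_\lambda(x)^2\psi_{\lambda'}(x)^2F_\beta(\lambda-\mu,\lambda'-\mu)\pa{v(\lambda)-v(\lambda')}^2 .
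\end{equation}
The hopping conductivity is $\sigma(\beta)=\inf_v\E\, D_v(0)$.
\end{definition}

The law of $D_v(x)$ does not depend on $x$, so $\sigma(\beta)$ is the least power per unit volume in a unit mean field. This is the usual variational formula for the conductivity of a stationary network \cite{F1,F2}.

Two objects enter the constant in Mott's law. The first is the rate of decay of the infinite volume Green's function at the Fermi energy,
\begin{equation}\label{defgamma}
\gamma(x)=-\lim_{k\to\infty}\tfrac1k\,\E\log\abs{G(0,kx;\mu)},\qquad x\in\Z^d.
\end{equation}
We show in Proposition~\ref{propnorm} that the limit exists and extends to a norm on $\R^d$, the Lyapunov norm. The second is a percolation threshold. Set
\begin{equation}\label{defPhi}
\Phi\pa{(x,t),(x',t')}=2\gamma(x-x')+h(t,t')\qtx{on}\R^d\times\R .
\end{equation}
Take a Poisson process of intensity $\alpha$ on $\R^d\times\R$ and join two of its points if $\Phi\le1$. We let $\alpha_c(\gamma)$ be the critical intensity for the existence of an infinite component. The graph contains a Gilbert graph on the points with $\abs t\le\frac14$, and its edges belong to a Gilbert graph on the points with $\abs t\le1$. Hence $0<\alpha_c(\gamma)<\infty$.

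Our main result is the following theorem.

\begin{theorem}\label{thmMott}
Let $H$ be an Anderson model on $\Z^d$, $d\ge2$, let $(I,\mu)$ be admissible, and assume \eqref{Fbound}. Then
\begin{equation}\label{Mott}
\lim_{\beta\to\infty}\frac{\log\sigma(\beta)}{(T_0\beta)^{1/(d+1)}}=-1,\qtx{where}T_0=\frac{\alpha_c(\gamma)}{n(\mu)} .
\end{equation}
\end{theorem}

The constant $T_0$ depends neither on $I$ nor on the bath. By lattice symmetry, $\gamma(e_1)\norm x\le\gamma(x)\le d\gamma(e_1)\norm x$. It follows by scaling that $T_0$ equals $\gamma(e_1)^d/n(\mu)$ up to a factor bounded above and below in terms of $d$. This is Mott's expression, with localization length $1/\gamma(e_1)$.

The Miller--Abrahams network treats the Pauli principle in a mean field approximation. Without this approximation the electrons perform an exclusion process on $\Sigma$. It is reversible for the Fermi--Dirac measure $\scal{\,\cdot\,}_\beta$, under which the occupation numbers $\xi_\lambda\in\set{0,1}$ are independent with mean $(1+\e^{\beta(\lambda-\mu)})^{-1}$. We define its conductivity by the Green--Kubo variational formula (see \cite[Part~II, Section~2.2]{Sp}). Consider the formal sums
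\[
U(\xi)=\sum_{\lambda\in\Sigma}(x_\lambda\cdot e_1)\xi_\lambda+\sum_{y\in\Z^d}g_{\omega^y}(\xi).
\]
Here $g$ is measurable and, for some constant $C_g$, the function $g_\omega(\xi)$ depends only on the $\xi_\lambda$ with $\norm{x_\lambda}\le C_g$ and changes by at most $C_g$ when one of them is changed. The increment $\nabla_{\lambda\lambda'}U$ caused by moving an electron from $\lambda$ to $\lambda'$ is well defined, and it differs from $(x_{\lambda'}-x_\lambda)\cdot e_1$ by a bounded amount. Let $D_U(x)$ be given by \eqref{Dv} with $(v(\lambda)-v(\lambda'))^2$ replaced by
\begin{equation}\label{dU}
\mathsf d_U(\lambda,\lambda')^2=\scal{(\nabla_{\lambda\lambda'}U)^2\mid\xi_\lambda=1,\ \xi_{\lambda'}=0}_\beta,
\end{equation}
and set $\sigma_{\mathrm{ex}}(\beta)=\inf_U\E\,D_U(0)$.

\begin{theorem}\label{thmex}
Under the hypotheses of Theorem~\ref{thmMott},
\[
-17\le\liminf_{\beta\to\infty}\frac{\log\sigma_{\mathrm{ex}}(\beta)}{(T_0\beta)^{1/(d+1)}}\le\limsup_{\beta\to\infty}\frac{\log\sigma_{\mathrm{ex}}(\beta)}{(T_0\beta)^{1/(d+1)}}\le-1 .
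\]
\end{theorem}

Thus Mott's exponent survives the exclusion rule. We do not determine the constant in this case.

Section~\ref{seclem} contains the lemmas on localizing boxes and on the Lyapunov norm, and Section~\ref{secsep} the estimates on finite volume spectra. In Section~\ref{seceig} we describe the eigenfunctions near the Fermi energy at the scale of a typical hop. Theorems~\ref{thmMott} and \ref{thmex} are proven in Section~\ref{secMott}, using percolation estimates from Appendix~\ref{apperc}. Constants $C,c>0$ without subscripts depend only on $d$, $\rho$, $I$, $\mu$, and the constants in \eqref{FM} and \eqref{Fbound}.

\section{Lemmas for the eigensystem analysis}\label{seclem}

\subsection{Preliminaries}

The following facts can be found in \cite{AW}. Let $\Th\subset\Z^d$ be finite. The spectrum of $H_\Th$ is almost surely simple. We write $\vphi_\nu$, $\nu\in\spec H_\Th$, for the real normalized eigenfunctions, extended by zero to $\Z^d$. For $0<t<1$ we have the a priori bound
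\begin{equation}\label{apriori}
\E\abs{G_\Th(x,y;E)}^t\le C_t .
\end{equation}
If $B\subset\R$ is a Borel set, which may depend on the $\omega_x$ with $x\ne y$, spectral averaging gives
\begin{equation}\label{specav}
\E\scal{\delta_y,\chi_B(H_\Th)\delta_y}\le\norm\rho_\infty\E\abs B .
\end{equation}
After decreasing $m$, condition \eqref{FM} implies that for every box $\La$
\begin{equation}\label{corr}
\E\sum_{\nu\in I\cap\spec H_\La}\abs{\vphi_\nu(x)\vphi_\nu(y)}\le C\e^{-m\norm{x-y}},\qquad \E\,\Gamma(x,y)\le C\e^{-m\norm{x-y}},
\end{equation}
where $\Gamma(x,y)=\sum_{\lambda\in\Sigma}\abs{\psi_\lambda(x)\psi_\lambda(y)}\le1$. By the definition of the centers,
\begin{equation}\label{center}
\sum_{\lambda\in\Sigma;\ x_\lambda=y}\psi_\lambda(x)^2\le\Gamma(x,y).
\end{equation}

Let $E\in I$, let $\La\subset\La'$ be boxes, and let $x,y\in\La$. The difference $G_{\La'}(x,y;E)-G_\La(x,y;E)$ is the sum of $G_\La(x,u;E)G_{\La'}(u',y;E)$ over neighbors $u\in\La$, $u'\in\La'\setminus\La$. Using the Cauchy--Schwarz inequality, \eqref{FM} and \eqref{apriori}, we see that $G_\La(x,y;E)$ converges in probability as $\La\uparrow\Z^d$. The limit $G(x,y;E)$ is symmetric and covariant, satisfies \eqref{FM} and \eqref{apriori}, and
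\begin{equation}\label{approx}
\E\abs{G(x,y;E)-G_\La(x,y;E)}^{s/2}\le C\e^{-c\dist(x,\Z^d\setminus\La)} .
\end{equation}
Since \eqref{approx} is uniform in $E\in I$, the map $E\mapsto G(x,y;E)$ is continuous in probability.

\subsection{Localizing boxes}

We have no information on eigenfunctions with eigenvalues outside $I$. In \cite{EK} they are suppressed by a Gaussian function of the Hamiltonian; for our purposes a polynomial is enough. Fix $A\ge1$ with $\norm{H-\mu}\le A$ almost surely, and set
\[
f_L(t)=\pa{1-A^{-2}(t-\mu)^2}^{\fl{L/2}} .
\]
On $[\mu-A,\mu+A]$ we have $0\le f_L\le1$, and $f_L(t)\ge\frac12$ if $\abs{t-\mu}\le1/L$. We fix $m_1\in(0,m/3]$ such that, for $L\ge2$, $f_L\le\e^{-m_1L}$ on $[\mu-A,\mu+A]\setminus I$.

\begin{definition}
A box $\La$ is $L$-localizing at $x$ if $\La_L(x)\subset\La$ and
\[
\sum_{\nu\in I\cap\spec H_\La}\abs{\vphi_\nu(x)}\norm{(H-\nu)\vphi_\nu}\le\e^{-m_1L}.
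\]
\end{definition}

Given $\Th\subset\Z^d$, let $\Th^+$ consist of $\Th$ and its neighbors. The vector $(H-\nu)\vphi_\nu$ is supported in $\La^+\setminus\La$ and is determined by the values of $\vphi_\nu$ on the inner boundary of $\La$. So the property depends only on the potential in $\La$. By \eqref{corr} and Markov's inequality, if $\La_L(x)\subset\La$ and $L$ is large,
\begin{equation}\label{probloc}
\P\set{\La\text{ is not $L$-localizing at }x}\le\e^{-m_1L}.
\end{equation}

Part (i) of the next lemma is a version of \cite[Lemma~2.2]{EK}. Part (ii) transfers lower bounds from finite to infinite volume, whatever the potential outside the box may be.

\begin{lemma}\label{lembox}
Let $\La$ be $L$-localizing at $x$, and let $0<\eta\le1$.
\begin{enumerate}[(i)]
\item If $\lambda\in\Sigma$, $\abs{\lambda-\mu}\le1/L$ and $\dist(\lambda,\spec H_\La)\ge\eta$, then
\[
\abs{\psi_\lambda(x)}\le4\eta^{-1}\e^{-m_1L}\norm{\chi_{\La^+}\psi_\lambda}.
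\]
\item Let $\nu\in\spec H_\La$ be at distance at least $2\eta$ from the other eigenvalues of $H_\La$. Suppose $\abs{\nu-\mu}\le1/L$, $W=[\nu-\eta,\nu+\eta]\subset I$, and $\vphi_\nu(x)\ne0$. Let
\[
\Sigma_x=\set{\lambda\in\Sigma\cap W;\ \abs{\psi_\lambda(x)}\ge\tfrac14\abs{\vphi_\nu(x)\scal{\psi_\lambda,\vphi_\nu}}}.
\]
Then
\[
\sum_{\lambda\in\Sigma_x}\scal{\psi_\lambda,\vphi_\nu}^2\ge1-65\,\eta^{-2}\e^{-2m_1L}\vphi_\nu(x)^{-2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Since $f_L$ has degree at most $L$ and $\La_L(x)\subset\La$,
\begin{equation}\label{expand}
f_L(H)\delta_x=f_L(H_\La)\delta_x=\sum_{\nu'\in I\cap\spec H_\La}f_L(\nu')\vphi_{\nu'}(x)\vphi_{\nu'}+w,
\end{equation}
where $w$ is supported in $\La$ and $\norm w\le\e^{-m_1L}$. Take the scalar product with $\psi_\lambda$. The left side gives $f_L(\lambda)\psi_\lambda(x)$, and $\scal{\vphi_{\nu'},\psi_\lambda}=(\lambda-\nu')^{-1}\scal{(H-\nu')\vphi_{\nu'},\psi_\lambda}$. This proves (i).

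For (ii) we apply $\chi_W(H)$ to \eqref{expand}. If $\nu'\ne\nu$, then $\norm{\chi_W(H)\vphi_{\nu'}}\le\eta^{-1}\norm{(H-\nu')\vphi_{\nu'}}$. Writing $\alpha_\lambda=\scal{\psi_\lambda,\vphi_\nu}$, we get
\[
\sum_{\lambda\in\Sigma\cap W}\abs{f_L(\lambda)\psi_\lambda(x)-f_L(\nu)\vphi_\nu(x)\alpha_\lambda}^2\le4\eta^{-2}\e^{-2m_1L}.
\]
A term with $\lambda\notin\Sigma_x$ is at least $\vphi_\nu(x)^2\alpha_\lambda^2/16$. To conclude, note that
\[
\norm{\chi_{\R\setminus W}(H)\vphi_\nu}\le\eta^{-1}\norm{(H-\nu)\vphi_\nu}\le\eta^{-1}\e^{-m_1L}\abs{\vphi_\nu(x)}^{-1}.\qedhere
\]
\end{proof}

\subsection{The Lyapunov norm}

For $E\in I$ we set $\tau_E(x,y)=-\log\abs{G(x,y;E)}$.

\begin{lemma}\label{lemtri}
Let $E\in I$. The random variables $\tau_E(x,y)$ are almost surely finite. For all $x,y,z\in\Z^d$, $u\ge0$ and $1\le q<\infty$,
\begin{gather}
\P\set{\tau_E(x,z)>\tau_E(x,y)+\tau_E(y,z)+u}\le C\e^{-u},\label{tri}\\
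\pa{\E\abs{\tau_E(x,y)}^q}^{1/q}\le C_q\pa{1+\norm{x-y}}.\label{moments}
\end{gather}
\end{lemma}

\begin{proof}
We work in a large box $\La$ and omit $E$. By the Schur complement formula at the site $y$,
\[
G_\La(x,y)=a_1/t,\qquad G_\La(y,z)=a_2/t,\qquad G_\La(x,z)=a_0+a_1a_2/t,
\]
where $t=\omega_y-a_3$ and the real numbers $a_0,\dots,a_3$ do not depend on $\omega_y$. So the inequality $\abs{G_\La(x,z)}<\theta\abs{G_\La(x,y)G_\La(y,z)}$ requires $a_1a_2\neq0$ and $\abs{t(1+bt)}<\theta$, with $b=a_0/(a_1a_2)$. One of $\abs{1+bt}$ and $\abs{bt}$ is at least $\frac12$, so $\abs t<2\theta$ or $\abs{t+1/b}<2\theta$. Integrating over $\omega_y$ and letting $\La\uparrow\Z^d$, we obtain
\begin{equation}\label{tri2}
\P\set{\abs{G(x,z)}<\theta\abs{G(x,y)G(y,z)}}\le8\norm\rho_\infty\theta .
\end{equation}

Now let $x$ and $y$ be equal or neighbors, and let $S=\set{x,y}^+$. The matrix $(G_\La(u,u'))_{u,u'\in S}$ is the inverse of $\operatorname{diag}(\omega_u)_{u\in S}+B$, where $B$ does not depend on the potential in $S$. The entries of $B$ are those of $-\Delta-E$, minus sums of boundedly many entries of $G_{\La\setminus S}$. Hence $\E\norm B^{1/2}\le C$ by \eqref{apriori}. If $x\ne y$ we have $B(x,y)=-1$, because $x$ has no neighbor outside $S$.

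By Cramer's rule, $G_\La(x,y)=P/P_0$ with $\abs{P_0}\le(C+\norm B)^{\abs S}$. The cofactor $P$ is affine in each $\omega_u$, $u\in S\setminus\set{x,y}$, and the product of all these variables has coefficient $\pm1$. We integrate them one at a time, using $\int\abs{at+b}^{-1/2}\rho(t)\,dt\le C\abs a^{-1/2}$, and get $\E\abs P^{-1/2}\le C$. The Cauchy--Schwarz inequality and Fatou's lemma give $\E\abs{G(x,y)}^{-1/(4\abs S)}\le C$.

By induction along a path, \eqref{tri2} now shows that all $G(x,z)$ are almost surely nonzero, and \eqref{tri} follows. The positive part of $\tau_E(x,y)$ satisfies \eqref{moments} by \eqref{tri} and Minkowski's inequality along a shortest path. The negative part does so by \eqref{apriori}.
\end{proof}

\begin{proposition}\label{propnorm}
The limit \eqref{defgamma} exists and extends to a norm on $\R^d$ that is invariant under permutations and reflections of the coordinates. Moreover:
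\begin{enumerate}[(i)]
\item For every $\theta>0$ there are $C_\theta<\infty$ and a neighborhood of $\mu$ such that, for $E$ in this neighborhood and all $x\in\Z^d$,
\[
\E\pa{\tau_E(0,x)-\gamma(x)}_+\le\theta\norm x+C_\theta .
\]
\item $\E\max_{x,y\in\La_N}\pa{\gamma(x-y)-\tau_\mu(x,y)}_+=o(N)$ as $N\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $a(x)=\E\,\tau_\mu(0,x)$. By \eqref{tri}, $a+C$ is subadditive. So the limit $\gamma$ exists, is subadditive and homogeneous, and $a\ge\gamma-C$. Jensen's inequality, \eqref{FM} and \eqref{moments} give $c\norm x\le\gamma(x)\le C\norm x$. Thus $\gamma$ extends to a norm, which inherits the symmetries of the model.

(i) Choose a finite set of vectors $u\in\Z^d$ such that $\norm u\ge1/\theta$, $a(u)\le\gamma(u)+\theta\norm u$, and the directions $u/\norm u$ are $\theta$-dense in the unit sphere. Every $x$ can be written as $ku+w$ with $u$ in this set, $0\le k\le\norm x/\norm u$, and $\norm w\le\theta\norm x+\norm u$. By Lemma~\ref{lemtri},
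\[
\E\Big(\tau_E(0,x)-\sum_{l=1}^{k}\tau_E((l-1)u,lu)\Big)_+\le C(k+\norm w+1)\le C\theta\norm x+C_\theta .
\]
Continuity in probability and \eqref{moments} give $\E\abs{\tau_E(0,u)-\tau_\mu(0,u)}\le1$ for $E$ near $\mu$. By the mean ergodic theorem at the energy $\mu$, the sum over $l$ then differs from $ka(u)$ by at most $2k+C_\theta$ in $L^1$. Since $ka(u)\le\gamma(x)+C\theta\norm x+C_\theta$, we have (i) with $C\theta$ in place of $\theta$.

(ii) It follows from (i) and $a\ge\gamma-C$ that
\begin{equation}\label{L1}
\max_{\norm x\le4N}\E\abs{\tau_\mu(0,x)-\gamma(x)}=o(N).
\end{equation}
Let $0<\delta<1$ and choose $k$ with $\delta N/2<2^k\le\delta N$. For $x\in\La_N$ and $0\le l\le k$ let $x^{(l)}=2^l\fl{x/2^l}$, coordinatewise. Set $M_l=\max_{x\in\La_N}\abs{\tau_\mu(x^{(l)},x^{(l+1)})}$. This is a maximum of at most $C(N/2^l)^d$ variables, so \eqref{moments} with $q=2d$ gives $\E M_l\le C\sqrt{N2^l}$.

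Let $Y$ be the maximum of $(\tau_\mu(x,z)-\tau_\mu(x,y)-\tau_\mu(y,z))_+$ over $x,y,z\in\La_{2N}$. Then $\E Y\le C\log N$ by \eqref{tri}. For $x,y\in\La_N$ we have
\[
\gamma(x-y)-\tau_\mu(x,y)\le\gamma(x^{(k)}-y^{(k)})-\tau_\mu(x^{(k)},y^{(k)})+C\delta N+2\sum_{l<k}M_l+2kY .
\]
There are at most $C_\delta$ pairs $(x^{(k)},y^{(k)})$. By \eqref{L1}, the expectation in (ii) is at most $C\sqrt\delta\,N+o(N)$, and $\delta$ is arbitrary.
\end{proof}

\section{Spectral separation}\label{secsep}

Summing \eqref{specav} over $y$ gives the Wegner estimate \cite{W}: for an interval $J$,
\begin{equation}\label{Wegner}
\E\tr\chi_J(H_\Th)\le\norm\rho_\infty\abs J\abs\Th .
\end{equation}
As in \cite[Section~3]{EK}, it separates the spectra of disjoint sets.

\begin{lemma}\label{lemsep}
Let $\Th,\Th'\subset\Z^d$ be finite and disjoint, $J$ an interval, and $\eta>0$. Then
\[
\P\set{\dist(J\cap\spec H_\Th,\spec H_{\Th'})\le\eta}\le C\eta\abs\Th\abs{\Th'}\min\set{1,\abs J}.
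\]
\end{lemma}

\begin{proof}
Condition on the potential in $\Th$ and apply \eqref{Wegner} to $H_{\Th'}$ around each point of $J\cap\spec H_\Th$. The expected number of these points is at most $C\abs\Th\min\set{1,\abs J}$.
\end{proof}

We also need two results of Minami \cite{Mi}.

\begin{lemma}\label{lemMinami}
For every box $\La$ and interval $J$,
\begin{equation}\label{Minami}
\P\set{\tr\chi_J(H_\La)\ge2}\le C\abs J^2\abs\La^2.
\end{equation}
If $(I,\mu)$ is admissible, then as $\abs\La\to\infty$ the point process $\set{\abs\La(\nu-\mu);\ \nu\in\spec H_\La}$ converges in distribution to the Poisson process on $\R$ of intensity $n(\mu)$.
\end{lemma}

\section{Eigensystem analysis at the hopping scale}\label{seceig}

In this section $R$ is a large integer. In Section~\ref{secMott} it will be the hopping length, $R\approx\beta^{1/(d+1)}$.

\subsection{The exact rate of decay}

\begin{proposition}\label{propdecay}
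Let $K\ge1$ and $\theta>0$. There are events $\cD_R$, depending only on the potential in $\La_{CKR}$, with $\P(\cD_R)\to1$ as $R\to\infty$, on which the following holds. For all $\lambda\in\Sigma$ with $\abs{\lambda-\mu}\le1/R$,
\begin{equation}\label{sharp}
\abs{\psi_\lambda(x)\psi_\lambda(y)}\le\e^{-\gamma(x-y)+\theta R}\qtx{for all}x,y\in\La_{KR}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\delta\in(0,\frac14)$, to be chosen at the end. Set
\[
\ell=\fl{\log R},\qquad L=\lceil4dm_1^{-1}\log R\rceil,\qquad b=\lceil\delta\ell\rceil,\qquad M=(2d+1)K.
\]
For $x\in\Z^d$ let $\hat x=b\fl{x/b}$ and $S_x=\set{y\in\Z^d;\ \gamma(y-x)\le\ell}$. Fix $A_0$, independent of $\delta$, such that $S_x^+\cup\La_{L+1}(x)\subset\La_{A_0\ell}(\hat x)$.

We call $z\in b\Z^d$ regular if the box $B=\La_{A_1\ell}(z)$ satisfies $\mu\notin\spec H_B$ and
\[
\abs{G_B(x,y;\mu)}\le\e^{-\gamma(x-y)+\delta\ell}\qtx{for all}x,y\in\La_{A_0\ell}(z).
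\]
If the constant $A_1>A_0$ is large enough, Proposition~\ref{propnorm}(ii) and \eqref{approx} show that the probability $q_R$ that $z$ is irregular tends to zero. We let $\cD_R$ be the event that:
\begin{enumerate}[(a)]
\item $\La_L(x)$ is $L$-localizing at $x$ for all $x\in\La_{MR}$.
\item If two of these boxes are disjoint, their spectra are at distance more than $2R^{-3d}$.
\item Every sequence of $N\ge\sqrt R$ distinct points of $b\Z^d\cap\La_{MR+b}$, with consecutive points within $(A_0+1)\ell$ of each other, has at most $\delta N$ irregular points.
\end{enumerate}
Condition (a) fails with probability $O(R^{-3d})$ by \eqref{probloc}, and (b) with probability $O(L^{2d}R^{-d})$ by Lemma~\ref{lemsep}. In (c) there are $O(R^d)C_\delta^N$ sequences of length $N$. Any $\delta N$ points of $b\Z^d$ include $c_\delta N$ points whose boxes $B$ are disjoint. So (c) fails with probability at most $O(R^d)\sum_{N\ge\sqrt R}(2C_\delta q_R^{c_\delta})^N$, and $\P(\cD_R)\to1$.

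Assume $\cD_R$, let $\lambda$ be as in the statement, and write $\psi=\psi_\lambda$. Call $x\in\La_{MR}$ resonant if $\dist(\lambda,\spec H_{\La_L(x)})<R^{-3d}$. By (b), any two resonant points are within $2L$ of each other. For a nonresonant $x\in\La_{MR}$ there are two cases.

\begin{enumerate}[(1)]
\item The point $\hat x$ is regular, with box $B$. We have
\[
(H_B-\mu)\chi_{S_x}\psi=(\lambda-\mu)\chi_{S_x}\psi+[H,\chi_{S_x}]\psi .
\]
The last term is bounded by $2d\max_{S_x^+}\abs\psi$ and is supported at points $y\in S_x^+$ with $\gamma(y-x)\ge\ell-\gamma(e_1)$. Also $\abs{\lambda-\mu}\le\e^{-\ell}$. Applying $(H_B-\mu)^{-1}$ we get, for large $R$,
\begin{equation}\label{step1}
\abs{\psi(x)}\le\e^{-(1-2\delta)\ell}\abs{\psi(x')}\qtx{for some}x'\in S_x^+.
\end{equation}
\item The point $\hat x$ is irregular. Then (a) and Lemma~\ref{lembox}(i) with $\eta=R^{-3d}$ give
\begin{equation}\label{step2}
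\abs{\psi(x)}\le\tfrac12\abs{\psi(x')}\qtx{for some}x'\in\La_{L+1}(x).
\end{equation}
\end{enumerate}

Start at $x\in\La_{KR}$ with $\psi(x)\ne0$ and apply \eqref{step1} or \eqref{step2} repeatedly. Since $\abs\psi$ at least doubles at each step, after finitely many steps we reach a point $x^*$ that is resonant or lies outside $\La_{MR}$. Erase the loops from the corresponding sequence of points of $b\Z^d$. What remains is a sequence of distinct points whose steps are among the original steps.

Suppose $N_1$ of these steps start at regular points and $N_2$ at irregular points. By (c), $N_2\le\delta(N_1+N_2)+\sqrt R$, and hence
\[
\gamma(x^*-x)\le(1+C\delta)\ell N_1+C\ell(N_2+1)\le(1+C\delta)\ell N_1+C\ell\sqrt R .
\]
We conclude that
\[
\abs{\psi(x)}\le\e^{-(1-2\delta)\ell N_1}\le\exp\set{-(1-C\delta)\gamma(x^*-x)+C\ell\sqrt R}.
\]

Do the same starting from $y$. If $x^*$ or $y^*$ lies outside $\La_{MR}$, the choice of $M$ gives $\gamma(x^*-x)+\gamma(y^*-y)\ge\gamma(x-y)$. Otherwise both are resonant, and the same inequality holds up to an error $C\ell$. Taking $\delta$ small in terms of $K$ and $\theta$, we obtain \eqref{sharp} for large $R$.
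\end{proof}

\subsection{Cells}\label{subcells}

Fix $r>0$ and $\eps$ with $1/\eps\in\N$, and let $R\in\eps^{-1}\N$. A cell is a pair $a=(i,j)\in\Z^d\times\Z$ with $\abs j\le r/\eps$. To it we attach a point, a box, and an energy interval:
\[
z_i=\eps Ri,\qquad Q_i=\Z^d\cap\eps R\pa{i+[-\tfrac12,\tfrac12)^d},\qquad J_j=\mu+\eps R^{-d}\pa{j+[-\tfrac12,\tfrac12)}.
\]
Let $\G_{\eps,r}$ be the graph on the cells in which $a\ne a'$ are adjacent if $\Phi(\eps a,\eps a')\le r$. We fix $C_0\ge1$ such that $\Phi$ changes by at most $C_0\eps$ when every coordinate of both arguments is moved by at most $\eps/2$.

\begin{definition}
The cell $(i,j)$ is occupied if $H_{Q_i}$ has an eigenvalue in $J_j$.
\end{definition}

The operators $H_{Q_i}$ are independent. By Lemma~\ref{lemMinami}, as $R\to\infty$ the set of occupied cells converges in finite dimensional distributions to Bernoulli site percolation with parameter
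\[
p_\eps=1-\exp\pa{-n(\mu)\eps^{d+1}}.
\]

We fix an integer $K\ge\max\set{r+2,\,r/\gamma(e_1),\,8r/m}$ and set $\eta=R^{-d-1}$. Note that $\norm{z_i-z_{i'}}\le KR$ for adjacent cells.

\begin{proposition}\label{propcells}
There are $M<\infty$, independent of $R$, and events $\cE_i$, $i\in\Z^d$, with the following properties. The event $\cE_i$ is the translate of $\cE_0$ by $z_i$, it depends only on the potential in $\La_{MR}(z_i)$, and $\P(\cE_i)\to1$ as $R\to\infty$. For large $R$ and every cell $a=(i,j)$, the following holds on $\cE_i$:
\begin{enumerate}[(i)]
\item Let $\lambda\in\Sigma\cap J_j$, $y\in Q_i$, and $\abs{\psi_\lambda(y)}\ge R^{-d}$. Then $a$ is occupied, and
\[
\abs{\psi_\lambda(x)}\le\e^{-\gamma(x-y)+2\eps R}\qtx{for all}x\in\La_{KR}(y).
\]
\item If $a$ is occupied, there is a probability measure $\pi_a$ on $\Sigma\cap J_j$ such that
\begin{equation}\label{pia}
\psi_\lambda(z_{i'})^2\ge\e^{-2\gamma(z_{i'}-z_i)-C\eps R}\,\pi_a(\lambda)\qtx{for all}\lambda\in\Sigma,\ z_{i'}\in\La_{KR}(z_i).
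\end{equation}
If in addition $a'=(i',j')$ is occupied and adjacent to $a$, and $\cE_{i'}$ holds, then the supports of $\pi_a$ and $\pi_{a'}$ are at distance at least $\eta$.
\end{enumerate}
\end{proposition}

The measure $\pi_a$ allows for the possibility that a distant resonance splits a local state among several eigenfunctions of $H$.

\begin{proof}
We take $i=0$. Let $M\ge2K$ be a large even integer, and set
\begin{gather*}
\La=\La_{MR},\qquad L'=MR/2,\qquad L=\lfloor(\log R)^2\rfloor,\qquad\cX=\eps R\Z^d\cap\La_{KR},\\
Q=Q_0,\qquad Q^\circ=\set{x;\ \La_L(x)\subset Q},\qquad\cJ=[\mu-KR^{-d},\mu+KR^{-d}].
\end{gather*}
The interval $\cJ$ contains the $R^{-d}$-neighborhood of each $J_j$. Since $d\ge2$, all of its points are within $1/L'$ of $\mu$ for large $R$. Given $\nu\in\spec H_\La$ and $y\in Q$, we call the pair $(\nu,y)$ thin if
\[
\abs{\vphi_\nu(x)}<\e^{-\gamma(x-y)-\eps R}\abs{\vphi_\nu(y)}\qtx{for some}x\in\cX .
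\]
We let $\cE_0$ be the event that:
\begin{enumerate}[(a)]
\item The event of Proposition~\ref{propdecay} holds, with parameters $2K$ and $\eps$.
\item $Q$ is $L$-localizing at each $x\in Q^\circ$, $\La_L(x)$ is $L$-localizing at $x$ for each $x\in Q$, and $\La$ is $L'$-localizing at each $x\in\cX$.
\item $\cJ\cap\spec H_{\La_L(x)}=\emptyset$ for all $x\in Q\setminus Q^\circ$, and $\tr\chi_{Q\setminus Q^\circ}\chi_{\cJ}(H_Q)\le\frac12$.
\item The set $\cJ\cap\spec H_Q$ is at distance more than $5\eta$ from the endpoints of the $J_j$, and from $\spec H_{Q_{i'}}$ for all $z_{i'}\in\cX\setminus\set0$.
\item Each eigenvalue of $H_\La$ in $\cJ$ is at distance at least $2\eta$ from the others.
\item The sum of $\vphi_\nu(y)^2$ over the thin pairs with $\nu\in\cJ$ is at most $\frac14$.
\end{enumerate}
For large $M$ this event depends only on the potential in $\La$.

Conditions (a) and (b) have probability tending to one by Proposition~\ref{propdecay} and \eqref{probloc}. Since $\abs{Q\setminus Q^\circ}=O(LR^{d-1})$, condition (c) fails with probability $O(L^{d+1}/R)$ by \eqref{Wegner} and \eqref{specav}. Condition (d) fails with probability $O(1/R)$ by \eqref{Wegner} and Lemma~\ref{lemsep}. So does (e), by \eqref{Minami} applied to $O(R)$ overlapping intervals of length $4\eta$.

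For (f) we use the ratio $G_\La(x,y;E)/G_\La(y,y;E)$. It is a rational function of $E$ that does not depend on $\omega_y$, and it equals $\vphi_\nu(x)/\vphi_\nu(y)$ at an eigenvalue $\nu$ with $\vphi_\nu(y)\ne0$. By \eqref{specav}, the sum in (f) has expectation at most
\[
\norm\rho_\infty\sum_{y\in Q}\sum_{x\in\cX}\int_{\cJ}\P\set{\abs{G_\La(x,y;E)}<\e^{-\gamma(x-y)-\eps R}\abs{G_\La(y,y;E)}}dE .
\]
With probability tending to one, uniformly in $x$, $y$ and $E$, we have
\begin{gather*}
\abs{G(x,y;E)}\ge\e^{-\gamma(x-y)-\eps R/2},\qquad\abs{G_\La(y,y;E)}\le R,\\
\abs{G(x,y;E)-G_\La(x,y;E)}\le\e^{-cMR},
\end{gather*}
by Proposition~\ref{propnorm}(i), \eqref{apriori} and \eqref{approx}. For large $M$ the integrand therefore tends to zero uniformly. Since $\abs Q\abs{\cX}\abs{\cJ}$ is bounded, $\P(\cE_0)\to1$.

We now assume $\cE_0$ and prove (i). We have $4\eta^{-1}\e^{-m_1L}<R^{-d}$. By Lemma~\ref{lembox}(i), every box that is $L$-localizing at $y$ has an eigenvalue within $\eta$ of $\lambda$. Applied to $\La_L(y)$, this gives $y\in Q^\circ$ by (c). Applied to $Q$, it then gives an eigenvalue of $H_Q$ within $\eta$ of $\lambda$, which lies in $J_j$ by (d). The decay estimate follows from (a).

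To prove (ii), let $\nu_0$ be the smallest eigenvalue of $H_Q$ in $J_j$, with normalized eigenfunction $\phi$. By (c), $\abs\phi\ge R^{-d}$ at some point of $Q^\circ$, so (b) gives
\[
\norm{(H_\La-\nu_0)\phi}=\norm{(H-\nu_0)\phi}\le R^d\e^{-m_1L}\le\eta/2 .
\]
Hence the spectral measure of $\phi$ for $H_\La$ has mass at least $\frac34$ in $(\nu_0-\eta,\nu_0+\eta)$. By (e) this interval contains exactly one eigenvalue $\nu$ of $H_\La$, and so $\norm{\chi_Q\vphi_\nu}^2\ge\frac34$. By (f), some pair $(\nu,y)$ with $\abs{\vphi_\nu(y)}\ge R^{-d}$ is not thin. It follows that
\[
\abs{\vphi_\nu(x)}\ge\e^{-\gamma(x)-C\eps R}\qtx{for all}x\in\cX .
\]

We apply Lemma~\ref{lembox}(ii), with $L'$ in place of $L$, at each $x\in\cX$. If $M$ is large in terms of $K$, the set $\Sigma'=\bigcap_{x\in\cX}\Sigma_x$ satisfies $\sum_{\lambda\in\Sigma'}\scal{\psi_\lambda,\vphi_\nu}^2\ge\frac12$. Let $\pi_a$ be the probability measure on $\Sigma'$ proportional to $\scal{\psi_\lambda,\vphi_\nu}^2$. Then $\psi_\lambda(x)^2\ge\frac1{32}\vphi_\nu(x)^2\pi_a(\lambda)$ for $x\in\cX$, which is \eqref{pia}. The support of $\pi_a$ lies within $2\eta$ of $\nu_0$, so the remaining assertions follow from (d).
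\end{proof}

\section{Mott's law}\label{secMott}

In this section we prove Theorems~\ref{thmMott} and \ref{thmex}. We set $r_c=T_0^{1/(d+1)}$. Given $r$ and $\eps$, we use the notation of Section~\ref{subcells}, with $R$ the smallest element of $\eps^{-1}\N$ such that $R^{d+1}\ge\beta$. Thus $R^{d+1}/\beta\to1$ as $\beta\to\infty$.

\subsection{The upper bound}

\begin{proposition}\label{propup}
$\limsup_{\beta\to\infty}\beta^{-1/(d+1)}\log\sigma(\beta)\le-r_c$.
\end{proposition}

\begin{proof}
Let $0<r<r_c$. By Lemma~\ref{lemdisc}, $p_\eps<p_c(\G_{\eps,r})$ for small $\eps$. We may assume $r_0=r-(C_0+9)\eps>0$. Call distinct $\lambda,\lambda'\in\Sigma$ linked if
\begin{equation}\label{link}
\psi_\lambda(x)^2\psi_{\lambda'}(x)^2\e^{-\beta h(\lambda-\mu,\lambda'-\mu)}>\e^{-r_0R}\qtx{for some}x\in\Z^d.
\end{equation}
Consider the components of $\Sigma$ for this relation. If the centers in a component form a set of diameter at most $2R^3$, we let $v$ be constant on the component, equal to the least first coordinate of these centers. On the other components we set $v(\lambda)=x_\lambda\cdot e_1$. Then $v$ is a voltage, and $\abs{v(\lambda)}\le2(R^3+\norm{x_\lambda})$. Since $\sum_\lambda\psi_\lambda(0)^2\le1$, it follows from \eqref{center} and \eqref{corr} that
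\begin{equation}\label{crude}
D_v(0)\le C\beta^\kappa\sum_y(R^3+\norm y)^2\,\Gamma(0,y),\qtx{so}\E\,D_v(0)^2\le R^C.
\end{equation}

Let $\Omega_0$ be the event that $\Gamma(x,y)\le\e^{-m\norm{x-y}/2}$ whenever $x\in\La_{2R^3}$ and $\norm{x-y}>KR$. Since $mK\ge8r$, we have $\P(\Omega_0^c)\le\e^{-3rR}$ for large $\beta$. On $\Omega_0$, inequality \eqref{center} has two consequences:
\begin{enumerate}[(a)]
\item If $x_\lambda\in\La_{2R^3}$, at least half of the mass of $\psi_\lambda$ lies in $\La_{KR}(x_\lambda)$. Hence $\abs{\psi_\lambda(x_\lambda)}\ge R^{-d}$, and at most $2\abs{\La_{2KR}}$ eigenvalues have their center in $\La_{KR}$.
\item If $x_\lambda\in\La_{R^3}$ and \eqref{link} holds at $x$, then $\norm{x-x_\lambda}\le KR$ and $\norm{x-x_{\lambda'}}\le KR$.
\end{enumerate}

Consider a link as in (b). Both eigenvalues are within $r_0R/\beta$ of $\mu$. So there are cells $a=(i,j)$ and $a'=(i',j')$ with $(x_\lambda,\lambda)\in Q_i\times J_j$ and $(x_{\lambda'},\lambda')\in Q_{i'}\times J_{j'}$. Suppose $\cE_i$ and $\cE_{i'}$ hold. By Proposition~\ref{propcells}(i) both cells are occupied, and \eqref{link} gives
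\[
2\gamma(x_\lambda-x_{\lambda'})+\beta h(\lambda-\mu,\lambda'-\mu)\le(r_0+8\eps)R .
\]
For large $\beta$ this implies $\Phi(\eps a,\eps a')\le r$, so $a$ and $a'$ are equal or adjacent.

Let $\Omega_1$ be the event that no chain of links leads from an eigenvalue centered in $\La_{KR}$ to one centered outside $\La_{R^3}$. We claim that
\begin{equation}\label{chain}
\P(\Omega_0\setminus\Omega_1)\le\e^{-3rR}\quad\text{for large }\beta.
\end{equation}
Take an integer $N>2M/\eps$. Call $w\in\Z^d$ bad if $\cE_i$ fails for some $i\in\La_{3N}(Nw)$, or if there is a path of occupied cells whose indices $i$ stay in $\La_{3N}(Nw)$, start in $\La_N(Nw)$, and end outside $\La_{2N}(Nw)$. These events are independent for points $w$ at mutual distance at least $8$. By Lemma~\ref{lemclassical}(i), their probability can be made arbitrarily small by taking first $N$ and then $\beta$ large.

On $\Omega_0\setminus\Omega_1$, stop a chain when it first leaves $\La_{R^3}$. By (b), its indices $i$ change by at most $N$ at each step. The chain is too long to stay in any $\La_{2N}(Nw)$, so by the discussion of links all the points $w=\fl{i/N}$ along it are bad. They contain a self-avoiding path of at least $cR^2/N$ bad points that starts in $\La_1$ and has steps of norm one. The Peierls bound for such paths gives \eqref{chain}.

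We now estimate $D_v(0)$ on $\Omega_0\cap\Omega_1$. The pairs with a center outside $\La_{KR}$ contribute at most
\[
C\beta^\kappa\sum_{\norm y>KR}(R^3+\norm y)^2\e^{-m\norm y/2}\le\e^{-3rR}.
\]
By (a) there are $O(R^{2d})$ other pairs. If such a pair is linked, then $v(\lambda)=v(\lambda')$. If it is not, it contributes at most $C\beta^\kappa R^6\e^{-r_0R}$. On the complement of $\Omega_0\cap\Omega_1$ we use \eqref{crude} and the Cauchy--Schwarz inequality. Altogether, $\sigma(\beta)\le R^C\e^{-r_0R}$ for large $\beta$. It remains to let $\eps\to0$ and $r\uparrow r_c$.
\end{proof}

\subsection{The lower bound}

We treat the network and the exclusion process together. Let $D$ be either $D_v$ or $D_U$, and accordingly let $\mathsf d(\lambda,\lambda')$ be either $\abs{v(\lambda)-v(\lambda')}$ or $\mathsf d_U(\lambda,\lambda')$.

\begin{proposition}\label{proplow}
Let $r>r_c$. For all small $\eps$ there is $\beta_0$ with the following property. Let $\beta\ge\beta_0$, and suppose there are constants $\cK,\cK'$ such that, almost surely,
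\begin{equation}\label{path}
\abs{(x_{\lambda_l}-x_{\lambda_0})\cdot e_1}\le\cK'+\cK\sum_{k=0}^{l-1}\mathsf d(\lambda_k,\lambda_{k+1})
\end{equation}
for all distinct $\lambda_0,\dots,\lambda_l\in\Sigma$ with $\beta\abs{\lambda_k-\mu}\le(r+\eps)R$. Then
\[
\E\,D(0)\ge\cK^{-2}\e^{-(r+C\eps)R}.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lemdisc}, $p_\eps>p_c(\G_{\eps,r})$ for small $\eps$. Call a cell $a=(i,j)$ open if it is occupied and $\cE_i$ holds. The open cells satisfy the hypotheses of Proposition~\ref{propcross}. So for large $\beta$ and $N$, the maximal number $\cN_N$ of disjoint open crossings of $\La_N$ satisfies $\E\,\cN_N\ge c_{\eps,r}N^{d-1}$.

For adjacent open cells $a=(i,j)$ and $a'=(i',j')$ we set
\[
\mathsf d(a,a')=\sum_{\lambda,\lambda'}\pi_a(\lambda)\pi_{a'}(\lambda')\,\mathsf d(\lambda,\lambda').
\]
On the supports of these measures we have $\abs{\lambda-\lambda'}\ge\eta$ and $\beta h(\lambda-\mu,\lambda'-\mu)\le(h(\eps j,\eps j')+\eps)R$. We use \eqref{Fbound}, apply \eqref{pia} to both cells at the point $z_{i'}$, and recall that $\Phi(\eps a,\eps a')\le r$. By Jensen's inequality,
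\begin{equation}\label{edge}
\mathsf d(a,a')^2\le\e^{(r+C\eps)R}D(z_{i'}).
\end{equation}

Let $u_a=\sum_\lambda\pi_a(\lambda)\norm{x_\lambda-z_i}$ if $a$ is open, and $u_a=0$ otherwise. By \eqref{pia} and \eqref{center}, $u_a\le\e^{C\eps R}\sum_y\norm{y-z_i}\Gamma(z_i,y)$. Thus $\sup_a\E\,u_a<\infty$.

Let $a_0,\dots,a_l$ be an open crossing, and pick the $\lambda_k$ independently with laws $\pi_{a_k}$. They need not be distinct, but \eqref{path} still holds, as is seen by erasing loops. Averaging, we get
\[
N\le\eps RN\le\cK'+u_{a_0}+u_{a_l}+\cK\sum_{k=0}^{l-1}\mathsf d(a_k,a_{k+1}).
\]
We sum over $\cN_N$ disjoint crossings. After shortening them, their endpoints lie in a deterministic set of $O(N^{d-1})$ cells. Taking expectations and using \eqref{edge},
\[
c_{\eps,r}N^d\le O(N^{d-1})+C_{\eps,r}\cK N^d\pa{\e^{(r+C\eps)R}\,\E\,D(0)}^{1/2}.
\]
We let $N\to\infty$. The constants $c_{\eps,r}$ and $C_{\eps,r}$ do not depend on $\beta$, so they can be absorbed in the exponential.
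\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmMott}]
Every voltage satisfies \eqref{path} with $\cK=1$ and $\cK'=2\sup\abs g$. Hence $\sigma(\beta)\ge\e^{-(r+C\eps)R}$ for $\beta\ge\beta_0$. We let $\beta\to\infty$, then $\eps\to0$ and $r\downarrow r_c$, and combine the result with Proposition~\ref{propup}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmex}]
If $v$ is a voltage, the choice $g_\omega(\xi)=\sum_{x_\lambda=0}g_\omega(\lambda)\xi_\lambda$ gives $U=\sum_\lambda v(\lambda)\xi_\lambda$ and $D_U=D_v$. Thus $\sigma_{\mathrm{ex}}\le\sigma$.

For the lower bound we show that every $U$ satisfies \eqref{path} with $\cK=C\e^{8B}$, where $B=(r+\eps)R$. This is a first moment version of the moving particle lemma (cf.\ \cite{Q}). Label $\lambda_0,\dots,\lambda_l$ by $0,\dots,l$, and fix all other occupation numbers. Let $\xi_0=1$ and $\xi_l=0$. Let $0=y_1<\dots<y_q$ be the occupied labels, and set $y_{q+1}=l$. For $p=q,q-1,\dots,1$, move the electron at $y_p$ to $y_{p+1}$, one label at a time. The net effect is to move one electron from $0$ to $l$, and each jump $k\to k+1$ is used exactly once.

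Let $\xi'$ be the configuration just before the jump $k\to k+1$, where $y_p\le k<y_{p+1}$. Then
\[
\xi'=\xi+\delta_l-\delta_{y_{p+1}}-\delta_{y_p}+\delta_k .
\]
So the Fermi--Dirac weight of $\xi$ is at most $\e^{4B}$ times that of $\xi'$. Moreover, $\xi$ is determined by $\xi'$, $k$, $y_p$ and $y_{p+1}$, and $\xi'$ vanishes on $[y_p,y_{p+1}]\setminus\set k$. Given $k$ and $\xi'$, there are therefore at most $(1+\ell_-)(1+\ell_+)$ choices of $\xi$. Here $\ell_-$ and $\ell_+$ are the numbers of consecutive empty labels of $\xi'$ just before $k$ and just after $k+1$.

Each occupation number takes either value with probability at least $\frac12\e^{-B}$. Hence $\scal{(1+\ell_\pm)^2}_\beta\le C\e^{2B}$. The variables $\ell_\pm$ are independent of each other and of the occupation of $k$ and $k+1$. The Cauchy--Schwarz inequality gives
\[
\scal{\xi_0(1-\xi_l)\abs{\nabla_{\lambda_0\lambda_l}U}}_\beta\le C\e^{6B}\sum_{k=0}^{l-1}\mathsf d_U(\lambda_k,\lambda_{k+1}).
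\]
Now $\scal{\xi_0(1-\xi_l)}_\beta\ge\frac14\e^{-2B}$, and $\nabla_{\lambda_0\lambda_l}U-(x_{\lambda_l}-x_{\lambda_0})\cdot e_1$ is bounded. This proves \eqref{path}. Proposition~\ref{proplow} yields $\sigma_{\mathrm{ex}}(\beta)\ge\e^{-(17r+C\eps)R}$ for large $\beta$, and we let $\eps\to0$ and $r\downarrow r_c$.
\end{proof}

\appendix

\section{Percolation of cells}\label{apperc}

Let $\G=\G_{\eps,r}$, with $2\eps\gamma(e_1)\le r$. We identify a subset of $\Z^d$ with the set of cells $(i,j)$ whose index $i$ belongs to it. The graph $\G$ is invariant under translations, permutations and reflections of $i$. Along an edge $i$ changes by at most some $k\in\N$ in norm. Every box induces a connected subgraph, since $(i,j)$ is adjacent to $(i,0)$ for $j\ne0$, and $(i,0)$ is adjacent to $(i\pm e_l,0)$. We write $\P_p$ for Bernoulli site percolation on $\G$, and $p_c=p_c(\G)$ for its critical point.

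\begin{lemma}\label{lemdisc}
Let $r_c=T_0^{1/(d+1)}$. If $r<r_c$, then $p_\eps<p_c(\G_{\eps,r})$ for small $\eps$. If $r>r_c$, then $p_\eps>p_c(\G_{\eps,r})$ for small $\eps$.
\end{lemma}

\begin{proof}
The function $\Phi$ is homogeneous of degree one. So the Poisson graph with intensity $\alpha$ and edges $\set{\Phi\le t}$ percolates if $\alpha t^{d+1}>\alpha_c(\gamma)$, and does not if $\alpha t^{d+1}<\alpha_c(\gamma)$. Declare a cell $a$ open if $\eps(a+[-\frac12,\frac12)^{d+1})$ contains a Poisson point. This is site percolation with parameter $1-\exp(-\alpha\eps^{d+1})$.

If $r<r_c$, take $\alpha>n(\mu)$ with $\alpha(r+C_0\eps)^{d+1}<\alpha_c(\gamma)$. An infinite cluster of cells would give an infinite Poisson component for $t=r+C_0\eps$, so there is none. If $r>r_c$, take $\alpha<n(\mu)$ with $\alpha(r-C_0\eps)^{d+1}>\alpha_c(\gamma)$. An infinite Poisson component for $t=r-C_0\eps$ gives an infinite cluster of cells.
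\end{proof}

The graph $\G$ is connected, quasi-transitive and amenable, so the following classical results apply. For (i) see \cite{AV}; (ii) is the theorem of Burton and Keane \cite{BK}, see \cite{HJ}.

\begin{lemma}\label{lemclassical}
\leavevmode
\begin{enumerate}[(i)]
\item If $p<p_c$, cluster sizes have exponential tails. In particular, the probability of an open path from $\La_N$ to $\Z^d\setminus\La_{2N}$ tends to zero as $N\to\infty$.
\item There is almost surely at most one infinite cluster. In particular, let $\mathcal U(t,N)$ be the event that at most one open cluster of $\La_N$ meets both $\La_t$ and $\La_N\setminus\La_{N-k}$. Then $\P_p(\mathcal U(t,N))\to1$ as $N\to\infty$, for each $t$.
\end{enumerate}
\end{lemma}

A crossing of $\La_N$ is a path in $\La_N$ from $\set{i_1\le-N/2}$ to $\set{i_1\ge N/2}$. Given a set of open cells, $\cN_N$ is the maximal number of vertex-disjoint open crossings.

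\begin{proposition}\label{propcross}
Let $p_c<p<1$. Let $X_R$ be translation invariant random sets of open cells, with a finite range of dependence that does not depend on $R$. Suppose they converge to $\P_p$ in finite dimensional distributions. Then there is $c_*>0$ such that $\E\,\cN_N\ge c_*N^{d-1}$ for all large $R$ and $N$.
\end{proposition}

For the Poisson model with the Euclidean norm and energies of one sign, a bound of this type is due to Faggionato and Mimun \cite{FMi}. We need energies of both signs and stability under perturbation, so we give a proof. It follows Grimmett and Marstrand \cite{GM}, with uniqueness used in place of seeds as in \cite{MT}.

\begin{proof}
Fix $p_0\in(p_c,p)$. Fix $\delta\in(0,p_0)$ such that the union of a $p_0$-percolation and $96$ independent $\delta$-percolations has parameter $p_1<p$. A face of $\La_n$ is an image of $\set{i\in\La_n;\ i_1>n-k,\ i_2,\dots,i_d\ge0}$ under permutations and reflections. There are $d2^d$ faces.

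\smallskip\noindent\emph{Step 1.} For every $\theta>0$ there are $t$ and $n\ge2(t+k+1)$ with the following property. If $S\subset\La_t$ has at least $t/k$ cells and $T$ is a face, then
\begin{equation}\label{face}
\P_{p_0}\set{\text{there is an open path in $\La_n$ from $S$ to $T$}}\ge1-\theta .
\end{equation}
Indeed, the events that a given cell is in the infinite cluster have probabilities bounded below, and their covariances tend to zero with the distance. By Chebyshev's inequality, $S$ meets the infinite cluster with probability at least $1-\theta'$, where $\theta'\to0$ as $t\to\infty$, uniformly in $S$. By symmetry and Harris' inequality, $\La_t$ is then joined to $T$ in $\La_n$ with probability at least $1-(\theta')^{1/(d2^d)}$. On $\mathcal U(t,n)$ these two events imply the event in \eqref{face}.

\smallskip\noindent\emph{Step 2.} We grow a connected set $S$ of cells, starting from $S_0=\La_{t+1}$. Let $\partial S$ be the set of cells outside $S$ that are adjacent to it. At all times, the cells of $S\setminus S_0$ are open in the union above, and the $p_0$-percolation has been revealed only within $S\cup\partial S$.

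A move starts from a cell of $S$, with index $i$, and from a face $T$ of the box $B=\La_n(i)$. At each cell of $B\cap\partial S$ we reveal a $\delta$-percolation not yet used there, and add the open cells to $S$. We then add the $p_0$-clusters adjacent to them in the part of $B$ outside the old $S\cup\partial S$. The move succeeds if the new $S$ meets $T$.

Given the past, a move fails with probability at most $\theta^\zeta$, where $\zeta=\log(1-\delta)/\log(1-p_0)\in(0,1)$. To see this we may assume $S\cap T=\emptyset$. Let $W$ be the set of cells of $B\cap\partial S$ that lie in $T$ or are adjacent to a $p_0$-open path to $T$ in $B\setminus(S\cup\partial S)$. Since $S$ is connected and not contained in $\La_t(i)$, it has at least $t/k$ cells in $\La_t(i)$. In a fresh $p_0$-percolation, every open path in $B$ from $S$ to $T$ contains an open cell of $W$. So \eqref{face} gives $\E(1-p_0)^{\abs W}\le\theta$. By Jensen's inequality, the probability of failure is $\E(1-\delta)^{\abs W}\le\theta^\zeta$.

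\smallskip\noindent\emph{Step 3.} Consider the blocks $\La_n(3nw)$, $w\in\set{0,\dots,N_0}^2\subset\Z^d$. Suppose $S$ meets a block. We attempt to reach a neighboring block by successive moves in its direction, each starting where the previous one met its face. We choose the faces so that each transverse coordinate moves toward that of the block centers. These coordinates then stay within $n$ of the centers, while the longitudinal one advances by between $n/2$ and $n$. So an attempt takes at most six moves, and it succeeds with conditional probability at least $1-6\theta^\zeta$.

We make at most one attempt for each block, and continue as long as possible. The attempt for $w$ takes place in $\La_{5n}(3nw)$. Thus a cell is involved in at most $16$ attempts, and $96$ $\delta$-percolations suffice. The set of blocks reached dominates the cluster of $0$ in site percolation on $\set{0,\dots,N_0}^2$ with parameter $1-6\theta^\zeta$.

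Let $\theta_0>0$. If $\theta$ is small, the Peierls argument shows that each block is reached with probability at least $1-\theta_0/12$, uniformly in $N_0$. So three quarters of the blocks are reached with probability at least $1-\theta_0/3$.

Set $\cL=3nN_0$ and $t'=t+k+1$. The same conclusion holds for the process started at $\cL e_1$. Hence, with $\P_{p_1}$-probability at least $1-2\theta_0/3$, at least $N_0^2/3$ blocks are joined by open paths in $\La_{2\cL}$ both to $\La_{t'}$ and to $\La_{t'}(\cL e_1)$. The blocks are disjoint and connected. When we raise $p_1$ to $p$, one of these blocks becomes completely open with probability tending to one as $N_0\to\infty$. For large $N_0$ we conclude that
\begin{equation}\label{twoseed}
\P_p\set{\text{there is an open path in $\La_{2\cL}$ from $\La_{t'}$ to $\La_{t'}(\cL e_1)$}}\ge1-\theta_0 .
\end{equation}

\smallskip\noindent\emph{Step 4.} Call $w\in\Z^d$ good if the translate by $\cL w$ of $\mathcal U(t',\cL/2)$ holds, together with the translates of the event in \eqref{twoseed} for all $2d$ directions. For large $N_0$ the probability that $w$ is good exceeds $1-(2d+1)\theta_0$ under $\P_p$, and hence also for $X_R$ with $R$ large. We take $\cL$ larger than the range of dependence of $X_R$, so that the good points have range of dependence at most $6$.

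If $\theta_0$ is small in terms of $d$, the good points dominate site percolation on $\Z^d$ with parameter $0.99$ \cite{LSS}. For this percolation, the expected maximal number of disjoint left-right crossings of a planar square is bounded below by a multiple of its side \cite[Theorem~11.1]{K}. Summing over parallel planes, we get on average at least $c(N/\cL)^{d-1}$ disjoint paths of good points across $\La_{N/\cL-3}$.

Along such a path, the events $\mathcal U$ join the open paths of \eqref{twoseed} into a crossing of $\La_N$. Each cell lies on at most $C$ of these crossings. By Menger's theorem, $\E\,\cN_N\ge c(N/\cL)^{d-1}$.
\end{proof}

\end{document}
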